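\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{\bf Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbf B}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title[Large critical solutions to 2D Navier-Stokes equations]{On large self-similar and scale-critical solutions to the two-dimensional Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
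We prove that the planar Navier-Stokes equations have a global smooth mild solution for every divergence-free initial velocity in $\dot B^{-1+2/p}_{p,\infty}(\R^2)$, $p<\infty$, and in particular in $L^{2,\infty}(\R^2)$. Neither smallness nor symmetry is assumed. All solutions in Kato's class obey a scale-invariant bound that is polynomial in the norm of the datum, and any scaling symmetry of the datum can be kept. Consequently, forward self-similar solutions exist for $(-1)$-homogeneous data of any H\"older regularity $\beta>-1$ on the unit circle. These ranges are sharp: existence fails for a homogeneous datum with $\beta=-1$, and the a priori bound fails in $BMO^{-1}$. The key idea is to transport the stream function of the infinite-energy part of the solution as a passive scalar, which removes the stretching term from the energy estimate for the rest.
\end{abstract}
\maketitle

\section{Introduction and Main Results}

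This paper concerns the Cauchy problem
\begin{equation}\label{NS}
\partial_tu-\Delta u+u\cdot\nabla u+\nabla\pi=0,\quad \dv u=0\quad\text{in }\R^2\times(0,\infty),\qquad u(\cdot,0)=u_0 .
\end{equation}
For $\lambda>0$ and $O\in O(2)$, the map
\begin{equation}\label{sym}
u(x,t)\mapsto\lambda O^{T}u(\lambda Ox,\lambda^2t),\qquad u_0(x)\mapsto \lambda O^Tu_0(\lambda Ox)
\end{equation}
sends solutions to solutions. A field is self-similar if it is fixed by all the dilations, and discretely self-similar if it is fixed by one dilation with $\lambda>1$. Rotated versions are defined in the same way \cite{BT17}. The natural spaces for such data are
\[
L^{2,\infty}\subset\dot B^{-1+2/p}_{p,\infty}\subset BMO^{-1}\subset\dot B^{-1}_{\infty,\infty},\qquad 2<p<\infty .
\]

Small data in the first three spaces give global solutions \cite{CP,KT}. Large planar data give global solutions if the vorticity is a finite measure \cite{GMO}, if $u_0\in\dot B^{-1+2/p}_{p,q}$ with $p,q<\infty$ \cite{GP}, or if $u_0$ is in the closure of the Schwartz class in $BMO^{-1}$ \cite{Ger}. Apart from the point vortex, these large-data classes contain no nonzero homogeneous field.

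In three dimensions, large self-similar solutions were constructed by Jia and \v Sver\'ak \cite{JS}, and the theory was extended to Besov data in \cite{BT18,AB}. It rests on the fact that the energy is supercritical there. In the plane, a homogeneous field carries the same energy on every dyadic annulus, and the problem was solved only recently. Gui, Liu and Xie \cite{GLX1} and Albritton, Guillod, Korobkov and Ren \cite{AGKR} constructed self-similar solutions for $u_0\in C^{0,\beta}(S^1)$, $\beta>0$. The strongest result known to us is \cite{GLX2}, which treats discretely self-similar data in $L^{2,\infty}$. This is the limit of the method used there, since for rougher data the heat flow has infinite Dirichlet integral. All three papers use the symmetry in their a priori estimates. It is suggested in \cite[Section 1.3]{AGKR} that existence might fail for some data in $L^{2,\infty}(\R^2)$ that are not self-similar, perhaps even for rotated self-similar ones.

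\subsection{Main results}
We write $\|\cdot\|_q$ for the norm of $L^q(\R^2)$, and set
\[
\|u\|_{K_q(T)}=\sup_{0<t<T}t^{\frac12-\frac1q}\|u(t)\|_q,\qquad K_q=K_q(\infty).
\]
For $2<p\le\infty$, let $\BB_p$ be the space of divergence-free tempered distributions with $\|u_0\|_{\BB_p}:=\|e^{t\Delta}u_0\|_{K_p}<\infty$. This is the divergence-free part of $\dot B^{-1+2/p}_{p,\infty}$. These spaces increase with $p$, so we may take $p\ge4$. With $\PP$ the Leray projection, put
\[
\Phi F(t)=\int_0^te^{(t-s)\Delta}\PP\dv F(s)\,ds .
\]

\begin{definition}
Let $4\le p<\infty$ and $u_0\in\BB_p$. A $K_p$-solution on $(0,T)$ is a field $u\in C((0,T);L^p)$ such that $\|u\|_{K_p(T)}<\infty$ and $u=e^{t\Delta}u_0-\Phi(u\otimes u)$. It is global if $T=\infty$.
\end{definition}

A $K_p$-solution is smooth for $t>0$. It is also a \emph{weak solution}, that is, a divergence-free field in $L^2_{loc}(\R^2\times[0,T))$ with
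\begin{equation}\label{weak}
\int_0^T\!\!\int_{\R^2}u\cdot(\partial_t\varphi+\Delta\varphi)+(u\otimes u):\nabla\varphi\,dx\,dt+\langle u_0,\varphi(\cdot,0)\rangle=0
\end{equation}
for all divergence-free $\varphi\in C_c^\infty(\R^2\times[0,T))$.

\begin{theorem}\label{thm:main}
Let $4\le p<\infty$ and $u_0\in\BB_p$. Then the following statements hold.
\begin{itemize}
\item[(i)] There is a global $K_p$-solution. If $u_0$ is invariant under a group $\Gamma$ of maps \eqref{sym} that contains an element with $\lambda>1$, then there is a $\Gamma$-invariant one.
\item[(ii)] Every $K_p$-solution on $(0,T)$, $0<T\le\infty$, satisfies
\[
\|u\|_{K_p(T)}\le C(p)\big(1+\|u_0\|_{\BB_p}\big)^{8p}.
\]
\item[(iii)] If $\|u_0\|_{\BB_p}\le\epsilon(p)$, the global $K_p$-solution is unique. No smallness is required of the solution.
\item[(iv)] If $u_0\in L^{2,\infty}$, every global $K_4$-solution satisfies, for $1<q\le\infty$,
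\[
\sup_{t>0}\|u(t)\|_{L^{2,\infty}}+\|u-e^{t\Delta}u_0\|_{K_q}\le C(\|u_0\|_{L^{2,\infty}},q).
\]
\end{itemize}
\end{theorem}

In polar coordinates, a divergence-free $(-1)$-homogeneous field has the form
\begin{equation}\label{hom}
u_0=\nabla^\perp\Big(\frac{\alpha}{2\pi}\log|x|+f(\theta)\Big)=\frac{\alpha}{2\pi}\frac{x^\perp}{|x|^2}-f'(\theta)\frac{x}{|x|^2},
\end{equation}
where $\nabla^\perp=(-\partial_2,\partial_1)$. If $f\in C^{0,\gamma}(S^1)$, then $u_0$ has regularity $\beta=\gamma-1$ on $S^1$. For $\gamma<1$ it need not be a function.

\begin{theorem}\label{thm:ss}
Let $0<\gamma\le1$, and let $u_0$ be given by \eqref{hom} with $A=|\alpha|+\|f\|_{C^{0,\gamma}(S^1)}<\infty$. Then \eqref{NS} has a self-similar solution $u\in C^\infty(\R^2\times(0,\infty))$, which is a $K_p$-solution for large $p$, and
\begin{equation}\label{point}
|u(x,t)|\le\frac{C(A,\gamma)\,t^{\frac{\gamma-1}2}}{(|x|+\sqrt t)^{\gamma}},\qquad
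|u(x,t)-e^{t\Delta}u_0(x)|\le\frac{C(A,\gamma)\,t^{\gamma-\frac12}}{(|x|+\sqrt t)^{2\gamma}} .
\end{equation}
\end{theorem}

The endpoints $\gamma=0$ and $p=\infty$ cannot be included.

\begin{theorem}\label{thm:end}
\begin{itemize}
\item[(i)] Let $\alpha=0$ and $f=\sum_{j\ge1}\cos(2^j\theta)$ in \eqref{hom}. Then $u_0\in\BB_\infty$, but for $\epsilon\ne0$ the datum $\epsilon u_0$ has no weak solution on any time interval.
\item[(ii)] For every $\Lambda>0$ there is $\psi_0\in H^\infty:=\bigcap_sH^s(\R^2)$ with $\|\psi_0\|_\infty\le18$ such that the finite-energy solution with datum $\nabla^\perp\psi_0$ has $\|u\|_{K_\infty}>\Lambda$. Hence $\|u\|_{K_\infty}$ admits no bound in terms of $\|u_0\|_{BMO^{-1}}$.
\end{itemize}
\end{theorem}

\begin{remark}
Theorem \ref{thm:ss} widens the range $\beta>0$ of \cite{GLX1,AGKR} to $\beta>-1$. For $\gamma=1$, \eqref{point} is the velocity estimate of \cite[Theorem 1.1(ii)]{GLX1}, now for data that are merely bounded on $S^1$. We do not revisit the gradient estimate or the refined decay proved there for smoother data. Parts (i) and (iv) of Theorem \ref{thm:main} give the existence and the $L^q$ bounds of \cite{GLX2} without discrete self-similarity, and they exclude the non-existence scenario of \cite{AGKR}.
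\end{remark}

\begin{remark}
Theorem \ref{thm:end}(ii) is a planar version of a theorem of Palasek \cite{Pal} on $\mathbb T^3$. The inverse cascade with repeated squaring is his idea; we implement it by a compactness argument. Cheskidov and Hou \cite{CH} characterize the data that admit weak solutions, and obtain global weak solutions, smooth for $t>0$, from data of infinite energy. Theorem \ref{thm:end}(i) is an elementary homogeneous example of an obstruction of that kind. The point of Theorem \ref{thm:main} is the scale-invariant class and the bound within it.
\end{remark}

\begin{remark}
We do not decide existence for data in $BMO^{-1}$ that lie in no $\BB_p$ with $p<\infty$, such as \eqref{hom} with a general continuous $f$. The exponent $8p$ is not optimized.
\end{remark}

\subsection{Main difficulties and the key ideas}
A critical datum feeds a bounded amount of energy into the flow per unit of $\log t$, over infinitely many such units. One must show that this energy does not pile up. Heuristically, a flow of energy $E\gg1$ spreads over a length of at most $E^{1/4}\sqrt t$, so it dissipates at least $\sqrt E$ per unit of $\log t$. This beats a bounded supply. We quantify it by a form of Schonbek's Fourier splitting \cite{Sch}. The resulting balance of supply and dissipation plays the role of the Dirichlet energy identities in \cite{GLX1,GLX2}.

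The gain $\sqrt E$ is weak, however. In Calder\'on's splitting $u=v+w$ \cite{Cal,GP}, with $v\in L^2$ and $w$ a solution of size $\epsilon$, the stretching term $\int(v\cdot\nabla w)\cdot v$ contributes about $\epsilon^2E$, which is too much. We therefore take $w=\nabla^\perp\phi$ and let $\phi$ be a passive scalar carried by $u$, like the flux function in planar magnetohydrodynamics. Then $w$ solves the induction equation, and \emph{the stretching term disappears from the equation for $v$}. The field $w$ may become large. But $\phi$ stays small by Nash's estimate, whatever the drift, and this suffices to control the large values of $w$.

The a priori bound is proved in Section \ref{sec:energy} and the pointwise estimates in Section \ref{sec:point}. Section \ref{sec:proof} contains the proofs of Theorems \ref{thm:main} and \ref{thm:ss}, and Section \ref{sec:end} that of Theorem \ref{thm:end}.

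\section{The splitting and the energy estimates}\label{sec:energy}

In this section we prove Theorem \ref{thm:main}(ii).

\subsection{Preliminaries}
Our convention is $\dv(f\otimes g)=f\cdot\nabla g$ for divergence-free $f$. We have $\PP\dv F=\nabla^\perp\cR F$, where $\cR=\Delta^{-1}\curl\dv$ is bounded on $L^q$ for $1<q<\infty$. We use three classical facts.

First, the kernel of $e^{t\Delta}\PP\dv$ is bounded by $C(|x|+\sqrt t)^{-3}$ \cite{LR}. Hence
\begin{equation}\label{bil}
\|\Phi F\|_{K_q(T)}\le C(q)\sup_{0<t<T}t^{1-\frac1q}\|F(t)\|_q,\qquad1\le q<\infty .
\end{equation}

Second, for $2<p<\infty$, a divergence-free datum in $L^p$ has a unique mild solution in $C([0,T_0];L^p)$. The time $T_0$, and the $L^p$ norms of all derivatives at positive times, are controlled by the $L^p$ norm of the datum \cite{Gi,LR}. Restarting a $K_p$-solution shortly before time $t$ and rescaling, we get
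\begin{equation}\label{smooth}
\|\partial_t^l\nabla^ju(t)\|_q\le C(\|u\|_{K_p(T)},p,j,l)\,t^{\frac1q-\frac{1+j}2-l},\qquad p\le q\le\infty .
\end{equation}

Third, let $b$ be bounded and divergence-free, and let $P(t,s)$ be the solution operator of $\partial_t+b\cdot\nabla-\Delta$ on $\R^2$. By Nash's argument \cite{Na,CL},
\begin{equation}\label{nash}
\|P(t,s)f\|_r\le\|f\|_r,\qquad\|P(t,s)f\|_\infty\le C(t-s)^{-1/r}\|f\|_r,\qquad 1\le r<\infty,
\end{equation}
with $C$ independent of $b$.

\subsection{The splitting}
Let $u$ be a $K_p$-solution on $(0,T)$, and put $M=\|u_0\|_{\BB_p}$ and $N=\|u\|_{K_p(T)}$. We assume
\begin{equation}\label{large}
N\ge(1+M)^{8p},\qquad N\ge N_0(p),
\end{equation}
and derive a contradiction for $N_0(p)$ large. Throughout this section $C$ and $c$ depend only on $p$, and $N_0$ is increased as needed. Set
\[
\kappa=N^{-\frac1{16p}},\qquad I=N^{\frac13},\qquad L=N^{p+2},\qquad k=k(t)=\frac{\kappa}{\sqrt t},
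\]
and let $r$ be the least integer with $r\ge192p(p+2)$. Then
\begin{equation}\label{par}
M^p\kappa^{-2p}\le N^{1/4},\qquad L^{3/r}\le\kappa^{-1/4}.
\end{equation}

We first remove the very low frequencies. Let $a(t)=e^{L^2t\Delta}u_0$. The smoothing estimates for the heat flow give
\begin{equation}\label{a}
\|a\|_{K_q}\le CM\ \ (p\le q\le\infty),\qquad\|a(t)\|_\infty\le k,\qquad\|\nabla a(t)\|_\infty\le\frac1{Lt}.
\end{equation}
Put
\begin{gather*}
g=-(L^2-1)\curl e^{L^2t\Delta/2}u_0,\qquad g_1=g\one_{\{|g|\le k^2\}},\qquad g_2=g-g_1,\\
h_i=e^{L^2t\Delta/2}g_i\quad(i=1,2).
\end{gather*}
Since $\nabla^\perp(h_1+h_2)=-(L^2-1)\Delta a$, we have
\begin{equation}\label{u-a}
u(t)-a(t)=\int_0^te^{(t-s)\Delta}\big[\nabla^\perp(h_1+h_2)-\PP\dv(u\otimes u)\big]ds .
\end{equation}

\begin{lemma}\label{lem:h}
For $t>0$ and $z\in L^2$,
\begin{gather}
\|h_1(t)\|_r\le\kappa^{3/2}t^{\frac1r-1},\label{h1}\\
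\Big\|\int_0^te^{(t-s)\Delta}\nabla^\perp h_2\,ds\Big\|_2\le\sqrt I,\qquad
|\langle\nabla^\perp h_2(t),z\rangle|\le\frac{\sqrt I}{t}\|e^{L^2t\Delta/4}z\|_2.\label{h2}
\end{gather}
\end{lemma}
\begin{proof}
We have $\|g\|_p^p\le CM^pL^2t^{1-p}$. By \eqref{par},
\[
\|g_1\|_r^r\le k^{2r-2p}\|g\|_p^p\le\kappa^{2r}L^3t^{1-r},\qquad
\|g_2\|_2^2\le k^{4-2p}\|g\|_p^p\le CN^{1/4}L^2/t .
\]
The first bound gives \eqref{h1}. By the second, the first norm in \eqref{h2} is at most
\[
CN^{1/8}\int_0^t\frac{L\,ds}{\sqrt{s(t+L^2s)}}\le CN^{1/8}\log L\le\sqrt I .
\]
It also gives $\|\nabla e^{L^2t\Delta/4}g_2\|_2\le CN^{1/8}/t\le\sqrt I/t$, which proves the last inequality.
\end{proof}

Fix $t_0\in(0,T)$ and let $b=u\one_{\{t\ge t_0\}}$. We define $\phi$ and $w=\nabla^\perp\phi$ by
\begin{equation}\label{phi}
\partial_t\phi+b\cdot\nabla\phi-\Delta\phi=H:=h_1-\cR F,\qquad\phi(0)=0,
\end{equation}
where
\[
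F=\begin{cases}(u\otimes u)\one_{\{|u|\le k\}},&t<t_0,\\ \cN(w^\flat),&t\ge t_0,\end{cases}
\qquad
\begin{aligned}
\cN(z)&=a\otimes a+2z\otimes a+z\otimes z,\\ w^\flat&=w\min\{1,k/|w|\}.
\end{aligned}
\]
For $t<t_0$ we have
\begin{equation}\label{Fearly}
\|F\|_r^r\le k^{2r-p}\|u\|_p^p\le\kappa^{2r-p}N^pt^{1-r},
\end{equation}
so Duhamel's formula defines $\phi(t)\in W^{1,r}$ for $t\le t_0$. Let $t_0<T'<T$. On $[t_0,T']$ the map $\phi\mapsto H-u\cdot\nabla\phi$ is globally Lipschitz from $W^{1,r}$ to $L^r$, because $u$ is bounded, $|a|,|w^\flat|\le k$, and $w\mapsto w^\flat$ is $1$-Lipschitz. Picard iteration gives a unique $\phi\in C([t_0,T'];W^{1,r})$. By the $L^r$ theory of the heat equation, $\phi$ and $w$ are bounded on $\R^2\times[t_0,T']$, and $\partial_t\phi$ and $\nabla^2\phi$ belong to $L^r$ there.

Applying $\nabla^\perp$ to \eqref{phi} gives
\begin{equation}\label{w}
\partial_tw-\Delta w+b\cdot\nabla w-w\cdot\nabla b=\nabla^\perp H .
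\end{equation}
Let $v=u-a-w$. The field $b\cdot\nabla w-w\cdot\nabla b$ is divergence-free, so \eqref{u-a} and \eqref{w} yield
\begin{equation}\label{v}
v(t)=\int_0^te^{(t-s)\Delta}\big[\nabla^\perp h_2-\PP\dv S\big]ds,\qquad S=u\otimes u-F-b\otimes w+w\otimes b .
\end{equation}
For $t<t_0$ we have $S=(u\otimes u)\one_{\{|u|>k\}}$, and hence
\begin{equation}\label{Searly}
\|S(t)\|_2^2\le k^{4-p}\|u\|_p^p\le N^{p+1}/t .
\end{equation}
For $t\ge t_0$, substituting $u=a+v+w$ gives
\begin{equation}\label{S}
S=(u+w)\otimes v+v\otimes a+S^\sharp,\qquad S^\sharp=\cN(w)-\cN(w^\flat),
\end{equation}
and $|S^\sharp|\le C|w|^2\one_{\{|w|>k\}}$. The term $v\otimes w$, which would produce $v\cdot\nabla w$, has cancelled.

By \eqref{h2} and \eqref{Searly}, $\|v(t_0)\|_2^2\le CN^{p+1}$. On $[t_0,T']$, \eqref{v}--\eqref{S} is a linear Volterra equation for $v\in L^\infty_tL^r$ with bounded coefficients $u+w$ and $a$. Its data $v(t_0)$, $\nabla^\perp h_2$ and $S^\sharp$ are bounded in $L^2\cap L^r$. It is uniquely solvable both in $L^\infty_tL^r$ and in $L^\infty_t(L^2\cap L^r)$, so $v$ and $S$ belong to $L^\infty_tL^2$. Therefore $v\in C_tL^2\cap L^2_tH^1$ on $[t_0,T']$, and the energy identity holds for $v$.

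\subsection{Proof of the energy estimates}
We measure $w$ by a functional that is quadratic only where $|w|\gtrsim k$. Let
\[
\rho(\sigma,t)=\Big(\frac{\sigma^2}{k^2+\sigma^2}\Big)^{r-2},\qquad G(z,t)=\int_0^{|z|}\rho(\sigma,t)\,\sigma\,d\sigma\quad(z\in\R^2).
\]
With $\rho=\rho(|z|,t)$, direct differentiation gives
\begin{equation}\label{G}
\begin{gathered}
\rho\le\min\{1,|z|/k\}^{2r-4}\le C\rho,\qquad c\rho|z|^2\le G\le\rho|z|^2,\qquad t\,\partial_tG\le CG,\\
\nabla_zG=\rho z,\qquad\rho\,\mathrm{Id}\le\nabla_z^2G\le C\rho\,\mathrm{Id}.
\end{gathered}
\end{equation}
From now on $\rho$ and $G$ are evaluated at $z=w(x,t)$. For $t\ge t_0$, define
\[
J=\int\rho|\nabla w|^2,\qquad Q=\int\rho|w|^4,\qquad\cE=\|v\|_2^2+2\int G,\qquad\cD=\|\nabla v\|_2^2+J .
\]
We have $w\in L^\infty_t(L^r\cap L^\infty)\cap L^r_tW^{1,r}$ and $\partial_tw\in L^r_tW^{-1,r}$ on $[t_0,T']$. By \eqref{G}, $\rho w\in L^{r'}_tW^{1,r'}$. This justifies the chain rule and the integrations by parts below, and shows that $\cE$ is locally absolutely continuous.

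We compare $\cE$ with the slowly decreasing barrier
\[
\bar E(t)=N^{3/4}+L(t_0/t)^{1/L}.
\]
For $t_0\le s\le t$ it satisfies
\begin{equation}\label{bar}
\bar E(t)\le2L,\qquad-t\bar E'(t)\le1,\qquad\bar E(s)\le(t/s)^{1/2}\bar E(t),\qquad Lt_0\le t\bar E(t).
\end{equation}

\begin{proposition}\label{prop:energy}
On $[t_0,T)$ we have $\cE<\bar E$, and $\cE'+\cD\le CI/t$ almost everywhere.
\end{proposition}

\begin{proof}
Since $\rho|w|^2\le\min\{|w|^2,k^{2-p}|w|^p\}\le C|v|^2+Ck^{2-p}|u-a|^p$, we have $\cE(t_0)\le CN^{p+1}<\bar E(t_0)$. Let $t_1\in(t_0,T)$ be such that $\cE\le\bar E$ on $[t_0,t_1]$. Steps 1--3 prove the differential inequality on this interval. Step 4 shows that $\cE(t_1)\ne\bar E(t_1)$. The proposition then follows by continuity.

\textbf{Step 1: Smallness of $\phi$.}
For $t\in[t_0,t_1]$ we have $|w^\flat|\le|u|+|a|+\min\{k,|v|\}$. Thus
\[
\|a\|_p^p+\|w^\flat\|_p^p\le C\big(N^p+\|v\|_2^2\big)t^{1-p/2}\le CLt^{1-p/2}.
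\]
Since $|a|,|w^\flat|\le k$, this and \eqref{Fearly} give $\|F\|_r^r\le C\kappa^{2r-p}Lt^{1-r}$ for all $t\le t_1$. Using \eqref{par} and \eqref{h1}, and then \eqref{nash} in Duhamel's formula for \eqref{phi}, we obtain
\begin{equation}\label{small}
\|\Theta(t)\|_r\le C\kappa^{3/2}t^{\frac1r-1},\qquad\|\phi(t)\|_\infty\le C\kappa^{3/2},\qquad\text{where }\Theta=|H|+|\phi|/t .
\end{equation}

\textbf{Step 2: The differential inequality.}
Writing one factor $w$ as $\nabla^\perp\phi$ and integrating by parts, we find $Q\le C\int|\phi|\rho|w|^2|\nabla w|\le C\|\phi\|_\infty(QJ)^{1/2}$. Hence
\begin{equation}\label{Q}
\|S^\sharp\|_2^2\le CQ\le C\kappa^3J .
\end{equation}
At a point where $\kappa\Theta^2>|w|^4$, we have $\rho\le(|w|/k)^{2r-4}\le(\kappa^{-3/2}t\Theta)^{r-2}$. Therefore, by \eqref{small} and \eqref{Q},
\[
\int\rho\Theta^2\le\kappa^{-1}Q+(\kappa^{-3/2}t)^{r-2}\|\Theta\|_r^r\le C\kappa^2(J+1/t).
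\]
The same integration by parts gives $\int\rho|w|^2\le C\int\rho|\nabla w||\phi|$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{lower}
\frac1t\int\rho|w|^2+\int\rho|\nabla w||H|\le C\int\rho|\nabla w|\Theta\le C\kappa(J+1/t).
\end{equation}

Test \eqref{w} with $\rho w$. The transport term gives $\int u\cdot\nabla G=0$. In $w\cdot\nabla u=w\cdot\nabla(a+v+w)$, the last part gives $\int w\cdot\nabla G=0$. By \eqref{G}, \eqref{a}, \eqref{Q} and \eqref{lower},
\begin{align*}
\frac d{dt}\int G+J&\le\int\rho|w|^2|\nabla v|+\frac Ct\int\rho|w|^2+C\int\rho|\nabla w||H|\\
&\le Q^{1/2}\|\nabla v\|_2+C\kappa(J+1/t)\le C\kappa(\cD+1/t).
\end{align*}
In the energy identity for $v$, the term $(u+w)\otimes v$ contributes nothing. So
\[
\frac12\frac d{dt}\|v\|_2^2+\|\nabla v\|_2^2\le\|\nabla a\|_\infty\|v\|_2^2+\|S^\sharp\|_2\|\nabla v\|_2+|\langle\nabla^\perp h_2,v\rangle| .
\]
The first term on the right is at most $2/t$, and the second is at most $C\kappa\cD$. We add the two inequalities, use \eqref{h2}, and absorb $C\kappa\cD$. This gives
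\begin{equation}\label{diff}
\cE'+\cD\le\frac Ct\Big(1+\sqrt I\,\|e^{L^2t\Delta/4}v(t)\|_2\Big).
\end{equation}

\textbf{Step 3: Low frequencies of $v$.}
Let $t\in[t_0,t_1]$, and suppose that $D_*\ge1$ satisfies
\begin{equation}\label{Dstar}
\int_s^t\cD\le D_*\big(1+\log(t/s)\big)\qquad\text{for all }s\in[t_0,t].
\end{equation}
We claim that
\begin{equation}\label{low}
\|e^{\tau\Delta}v(t)\|_2\le\sqrt I+C\big(D_*\bar E(t)\,t/\tau\big)^{1/2}\qquad\text{for all }\tau>0 .
\end{equation}
By \eqref{S}, $|S|\le C(|v|^2+k|v|+|w|^2\one_{\{|w|>k\}})$ for times after $t_0$. Ladyzhenskaya's inequality, \eqref{Q} and \eqref{bar} give
\[
\|S(s)\|_2\le C\bar E(t)^{1/2}(t/s)^{1/4}\big(\cD(s)^{1/2}+s^{-1/2}\big),\qquad t_0\le s\le t .
\]
Apply the Cauchy-Schwarz inequality and \eqref{Dstar} on each interval $[2^{-j-1}t,2^{-j}t]\cap[t_0,t]$. On $(0,t_0)$ use \eqref{Searly} and \eqref{bar}. We get
\[
\int_0^t\|S\|_2\,ds\le2\sqrt{Lt_0}+C\big(D_*\bar E(t)t\big)^{1/2}\sum_{j\ge0}2^{-j/4}\sqrt{1+j}\le C\big(D_*\bar E(t)t\big)^{1/2}.
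\]
Now \eqref{low} follows from \eqref{v}, \eqref{h2} and $\|e^{\tau\Delta}\PP\dv S\|_2\le\tau^{-1/2}\|S\|_2$.

Since $\|v\|_2^2\le\cE\le2L$, \eqref{diff} gives $\cE'+\cD\le CL/t$. So \eqref{Dstar} holds with $D_*=CL$ for every $t\in[t_0,t_1]$. Taking $\tau=L^2t/4$ in \eqref{low}, we find $\|e^{L^2t\Delta/4}v(t)\|_2\le\sqrt I+C$. Returning to \eqref{diff}, we obtain
\begin{equation}\label{diff2}
\cE'+\cD\le CI/t\qquad\text{a.e. on }[t_0,t_1].
\end{equation}

\textbf{Step 4: The barrier is not reached.}
Suppose that $\cE(t_1)=\bar E(t_1)$. For $s\in[t_0,t_1]$, \eqref{bar} gives
\[
\cE(s)-\cE(t_1)\le\bar E(s)-\bar E(t_1)\le\log(t_1/s).
\]
Hence \eqref{diff2} implies $\int_s^{t_1}\cD\le CI\log(t_1/s)$. This has two consequences. First, \eqref{Dstar} holds at $t=t_1$ with $D_*=CI$. Second, there are times $s_n\uparrow t_1$ at which \eqref{lower} holds and $t_1\cD(s_n)\le CI$.

Let $\mu\ge1$ and $\tau=\mu t_1$. By Plancherel's theorem, $\|v\|_2\le\|e^{\tau\Delta}v\|_2+\sqrt\tau\|\nabla v\|_2$. Together with \eqref{lower}, this gives
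\[
\cE(s_n)\le2\|e^{\tau\Delta}v(s_n)\|_2^2+C\mu I .
\]
Let $n\to\infty$ and use \eqref{low}. Then $\bar E(t_1)\le C_1I\bar E(t_1)/\mu+C\mu I$ for some $C_1=C_1(p)\ge1$. The choice $\mu=2C_1I$ yields $\bar E(t_1)\le CI^2=CN^{2/3}$. This contradicts $\bar E\ge N^{3/4}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(ii)}
We first show that
\begin{equation}\label{final}
\sqrt t\,\|u(t)\|_\infty+\|u(t)\one_{\{|u|>4k\}}\|_2\le CN^{3/8},\qquad0<t<T .
\end{equation}
By scaling we may assume $t=1<T$. Choose $t_0<1/2$ so small that $\bar E\le2N^{3/4}$ on $[1/2,1]$. Proposition \ref{prop:energy} gives
\[
\sup_{[1/2,1]}\cE+\int_{1/2}^1\cD\le CN^{3/4}.
\]
Let $m=2r-2$ and $w^\sharp=w-w^\flat$. On $[1/2,1]$, \eqref{G} gives
\[
\|w^\flat\|_m^m+\|w^\sharp\|_2^2\le C\cE,\qquad\|\nabla w^\sharp\|_2^2\le CJ .
\]
Since $u=(a+w^\flat)+(v+w^\sharp)$ and $H^1\subset L^m$, it follows that $\int_{1/2}^1\|u\|_m^2\,dt\le CN^{3/4}$.

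The vorticity $\omega=\curl u$ satisfies $\frac d{dt}\|\omega\|_m^m=-m(m-1)\int\omega^{m-2}|\nabla\omega|^2$. Also,
\[
\|\omega\|_m^m=\int\omega^{m-1}\curl u\le C\|u\|_m\|\omega\|_m^{\frac m2-1}\Big(\int\omega^{m-2}|\nabla\omega|^2\Big)^{1/2}.
\]
Unless $\omega(1)=0$, we deduce that $\frac d{dt}\|\omega\|_m^{-2}\ge c\|u\|_m^{-2}$ on $[1/2,1]$. By Jensen's inequality and the Calder\'on-Zygmund estimate,
\[
\|\nabla u(1)\|_m^2\le C\|\omega(1)\|_m^2\le C\int_{1/2}^1\|u\|_m^2\,dt\le CN^{3/4}.
\]
At $t=1$ we have $|a+w^\flat|\le2k$ and $\|v+w^\sharp\|_2\le CN^{3/8}$. Morrey's inequality on unit balls now bounds the first term in \eqref{final}. The second term is bounded because $|u|\le2|v+w^\sharp|$ wherever $|u|>4k$.

By \eqref{final} and interpolation,
\[
\|u\otimes u\|_p\le4k\|u\|_p+\|u\one_{\{|u|>4k\}}\|_{2p}^2\le C\big(\kappa N+N^{3/4}\big)t^{\frac1p-1}.
\]
So \eqref{bil} gives $N\le M+C\kappa N+CN^{3/4}$. This contradicts \eqref{large} when $N_0$ is large. Hence $N\le\max\{N_0(p),(1+M)^{8p}\}$. \qed

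\section{A Liouville theorem and pointwise decay}\label{sec:point}

The uniform bound lets us obtain decay by compactness. In this section $4\le p<\infty$.

\begin{lemma}\label{lem:comp}
Let $u_n$ be global $K_p$-solutions whose data $u_{0,n}$ are bounded in $\BB_p$. Suppose that $e^{t\Delta}u_{0,n}\to e^{t\Delta}u_0$ pointwise. Then a subsequence converges locally uniformly in $\R^2\times(0,\infty)$ to a global $K_p$-solution with datum $u_0$.
\end{lemma}
\begin{proof}
By Theorem \ref{thm:main}(ii), the bounds \eqref{smooth} are uniform in $n$. So a subsequence converges locally uniformly, and its limit $u$ obeys the same bounds. For $s<t$, the kernel of $e^{(t-s)\Delta}\PP\dv$ is integrable. Hence $e^{(t-s)\Delta}\PP\dv(u_n\otimes u_n)(s)$ converges pointwise to the same expression for $u$. It is bounded by
\[
C\min\{(t-s)^{-\frac12}s^{-1},\ (t-s)^{-\frac12-\frac2p}s^{\frac2p-1}\},
\]
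which is integrable on $(0,t)$. We may thus pass to the limit in the integral equation.
\end{proof}

\begin{lemma}\label{lem:liou}
The only global $K_p$-solution with $u_0=0$ is $u=0$.
\end{lemma}
\begin{proof}
By \eqref{smooth}, $u\in K_q$ for $q\ge p$. Since $u=-\Phi(u\otimes u)$, \eqref{bil} shows that $u\in K_{2q}$ implies $u\in K_q$ for $1\le q<\infty$. Hence $u\in K_1\cap K_2$. Put $E=\|u\|_2^2$. The energy identity and Nash's inequality give
\[
E'=-2\|\nabla u\|_2^2\le-cE^2/\|u\|_1^2\le-c'E^2/t
\]
with $c'>0$. If $E(t)>0$, then $1/E(t)\ge c'\log(t/s)$ for all $s<t$. This is impossible as $s\to0$.
\end{proof}

\begin{lemma}\label{lem:loc}
For $M,\delta>0$ there is $R=R(M,\delta,p)$ with the following property. Let $u$ be a global $K_p$-solution with $\|u_0\|_{\BB_p}\le M$. If
\[
\sqrt s\,|e^{s\Delta}u_0(y)|\le1/R\qquad\text{for }|y-x|\le R\sqrt t,\ 0<s\le Rt,
\]
then $\sqrt t\,|u(x,t)|\le\delta$.
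\end{lemma}
\begin{proof}
Otherwise there are counterexamples $u_n$ with $R=n$. After translation and scaling, $(x,t)=(0,1)$. Then $e^{s\Delta}u_{0,n}\to0$ pointwise. Lemma \ref{lem:comp} gives a solution with zero datum and $|u(0,1)|\ge\delta$, which contradicts Lemma \ref{lem:liou}.
\end{proof}

Let $X_\gamma$ be the space with norm
\[
\|z\|_{X_\gamma}=\sup_{x,t}\sqrt t\,(1+|x|/\sqrt t)^\gamma|z(x,t)| .
\]
It embeds in $K_p$ when $p>2/\gamma$. The following linear estimate is of a standard type; compare \cite[Lemma 4.1]{JS} and \cite{GLX1,AGKR}. Its proof is in Appendix \ref{app}.

\begin{lemma}\label{lem:ker}
If $0<\gamma\le2$, then $\|\Phi F\|_{X_\gamma}\le C(\gamma)\|\sqrt t\,F\|_{X_\gamma}$.
\end{lemma}

\begin{proposition}[Pointwise decay]\label{prop:point}
Let $0<\gamma\le1$, $p>2/\gamma$, and $\|e^{t\Delta}u_0\|_{X_\gamma}\le A$. Then every global $K_p$-solution satisfies
\[
\|u\|_{X_\gamma}+\|u-e^{t\Delta}u_0\|_{X_{2\gamma}}\le C(A,\gamma,p).
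\]
\end{proposition}
\begin{proof}
Theorem \ref{thm:main}(ii) and \eqref{smooth} give $\|u\|_{K_\infty}\le C(A,\gamma,p)$. Let $\delta>0$. By Lemma \ref{lem:loc}, there is $R'=R'(A,\gamma,p,\delta)$ such that $u'=u\one_{\{|x|\ge R'\sqrt t\}}$ has $\|u'\|_{K_\infty}\le\delta$. We write
\[
u+\Phi(u'\otimes u)=e^{t\Delta}u_0-\Phi((u-u')\otimes u).
\]
Fix $\delta=\delta(\gamma,p)$ so small that $z\mapsto\Phi(u'\otimes z)$ has norm at most $1/2$ both on $K_p$ and on $X_\gamma$. This is possible by \eqref{bil} and Lemma \ref{lem:ker}. The right-hand side is bounded in $X_\gamma$ by $C(A,\gamma,p)$, since $u-u'$ is supported in $|x|\le R'\sqrt t$. The Neumann series for $u$ therefore converges in both spaces, and $\|u\|_{X_\gamma}\le C(A,\gamma,p)$. Lemma \ref{lem:ker} with exponent $2\gamma$ then bounds $\Phi(u\otimes u)$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
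Part (ii) was proved in Section \ref{sec:energy}. Put $M=\|u_0\|_{\BB_p}$.

\textbf{Step 1: Existence.}
The datum $e^{\Delta/n}u_0$ lies in $L^p$ and has norm at most $M$ in $\BB_p$. Its local solution has finite $K_p(T)$ norm for every $T$ below the maximal time of existence. By (ii), its $L^p$ norm cannot blow up, so it is a global $K_p$-solution. Lemma \ref{lem:comp} gives a global solution with datum $u_0$.

\textbf{Step 2: Invariant solutions when $e^{t\Delta}u_0\in X_1$.}
We use the Leray-Schauder degree, as in \cite{JS,GLX1}. Let $Y$ be the Banach space of continuous $\Gamma$-invariant fields in $X_1$. For $z\in Y$ and $0\le\sigma\le1$, set
\[
\mathcal K(z,\sigma)=-\Phi\big((\sigma e^{t\Delta}u_0+z)\otimes(\sigma e^{t\Delta}u_0+z)\big).
\]
By Lemma \ref{lem:ker}, $\mathcal K$ is continuous into $Y$ and maps bounded sets to bounded subsets of $X_2$. By interior parabolic estimates, these subsets are equicontinuous on compact subsets of $\R^2\times(0,\infty)$. If $\Gamma$ contains an element with factor $\lambda>1$, the norm of $Y$ is determined by the times $1\le t\le\lambda^2$. So $\mathcal K$ is compact by the Arzel\`a-Ascoli theorem.

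If $z=\mathcal K(z,\sigma)$, then $\sigma e^{t\Delta}u_0+z$ is a $K_p$-solution with datum $\sigma u_0$. Proposition \ref{prop:point} bounds $z$ in $Y$ uniformly in $\sigma$. If $z=\mu\mathcal K(z,0)$ with $0\le\mu\le1$, then $\mu z$ is a solution with zero datum, so $z=0$ by Lemma \ref{lem:liou}. Thus $\mathrm{Id}-\mathcal K(\cdot,1)$ has degree one on a large ball, and a fixed point exists.

\textbf{Step 3: General invariant data.}
Let $\zeta(s)=\curl e^{s\Delta}u_0$, so that $\|\zeta(s)\|_q\le CMs^{\frac1q-1}$ for $p\le q\le\infty$. Then $u_0=-2\int_0^\infty\nabla^\perp e^{s\Delta}\zeta(s)\,ds$ in the sense of distributions. Define
\[
u_0^R=-2\int_0^\infty\nabla^\perp e^{s\Delta}\big[\one_{\{|x|\le R\sqrt s\}}\zeta(s)\big]ds .
\]
This field is divergence-free and $\Gamma$-invariant. We have
\[
\|e^{t\Delta}u_0^R\|_p\le CM\int_0^\infty(t+s)^{-\frac12}s^{\frac1p-1}ds=CMt^{\frac1p-\frac12},
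\]
and $e^{t\Delta}u_0^R\to e^{t\Delta}u_0$ pointwise as $R\to\infty$, by dominated convergence. The bracket has $L^1$ norm at most $CMR^2$ and is supported in $|x|\le R\sqrt s$. Hence
\[
|e^{t\Delta}u_0^R(x)|\le C(R)M\int_0^\infty\frac{ds}{(|x|+\sqrt{t+s})^3}\le\frac{C(R)M}{|x|+\sqrt t}.
\]
Step 2 gives an invariant solution for each $R$. Lemma \ref{lem:comp} gives an invariant solution with datum $u_0$. This completes the proof of (i).

\textbf{Step 4: Parts (iii) and (iv).}
We have $\|e^{t\Delta}u_0\|_{K_\infty}\le CM$. Given $\delta>0$, Lemma \ref{lem:loc} shows that every global solution has $\|u\|_{K_\infty}\le\delta$ once $M$ is small. For two such solutions, \eqref{bil} gives $\|u-\tilde u\|_{K_p}\le C\delta\|u-\tilde u\|_{K_p}$. This proves (iii).

If $u_0\in L^{2,\infty}$, then $u_0\in\BB_4$, so (ii) and \eqref{smooth} bound $u$ in $K_4\cap K_\infty$. By \eqref{bil}, $u-e^{t\Delta}u_0$ is bounded in $K_2$. Hence $u(t)$ is bounded in $L^{2,\infty}$. Interpolation bounds $u$ in $K_{2q}$ for every $q>1$, and \eqref{bil} gives (iv) for $q<\infty$. The case $q=\infty$ follows from the $K_\infty$ bounds.
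\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ss}]
Let $\mathcal G$ be the heat kernel at time one, and regard $f$ as a $0$-homogeneous function. Since $\int\nabla\mathcal G=0$ and $\big|\frac z{|z|}-\frac y{|y|}\big|\le\frac{2|y-z|}{|y|}$, we have
\begin{equation}\label{holder}
|\nabla e^\Delta f(y)|\le\int|\nabla\mathcal G(y-z)|\,|f(z)-f(y)|\,dz\le\frac{C\|f\|_{C^{0,\gamma}(S^1)}}{(1+|y|)^{\gamma}}.
\end{equation}
The heat flow of the point vortex at time one is $\frac\alpha{2\pi}\frac{y^\perp}{|y|^2}(1-e^{-|y|^2/4})$. By scaling, $\|e^{t\Delta}u_0\|_{X_\gamma}\le CA$. So $u_0\in\BB_p$ for $p=4/\gamma$. Apply Theorem \ref{thm:main}(i) with $\Gamma$ the group of all dilations. Proposition \ref{prop:point} gives \eqref{point}.
\end{proof}

\section{Failure at the endpoint}\label{sec:end}

\subsection{Proof of Theorem \ref{thm:end}(i)}
Let $f_m=\cos m\theta$ with $m\ge1$. By \eqref{holder} with $\gamma=1$, we have $|\nabla e^\Delta f_m(y)|\le Cm/(1+|y|)$. Writing $f_m=m^{-1}x^\perp\cdot\nabla\sin m\theta$ and integrating by parts, we also get $|\nabla e^\Delta f_m(y)|\le C(1+|y|)/m$. The same identity shows that the series for $f$ converges in $\mathcal S'$. Summing the smaller of the two bounds over $m=2^j$ gives $\|e^\Delta u_0\|_\infty\le C$. By homogeneity, $u_0\in\BB_\infty$.

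Suppose that $u$ is a weak solution with datum $\epsilon u_0$. Take $0\le\chi\in C_c^\infty(1,2)$ with $\chi\ne0$, and $\eta\in C_c^\infty([0,1))$ with $\eta(0)=1$. For large $m=2^j$, use in \eqref{weak} the test field
\[
\varphi=m^{-2}\eta(m^2t)\,\nabla^\perp\big(\chi(|x|)\cos m\theta\big).
\]
Then $\langle u_0,\varphi(\cdot,0)\rangle=\pi\int\chi(\sigma)\,d\sigma/\sigma$, which is positive and independent of $m$. On the other hand, $|\nabla\varphi|\le C$ and $|\partial_t\varphi|+|\Delta\varphi|\le Cm$, and $\varphi$ is supported in $Q_m=\{|x|\le2\}\times[0,m^{-2}]$. So the integral in \eqref{weak} is at most
\[
C\|u\|_{L^2(Q_m)}+C\|u\|_{L^2(Q_m)}^2
\]
in absolute value. This tends to zero as $m\to\infty$, a contradiction. \qed

\subsection{Proof of Theorem \ref{thm:end}(ii)}
For $\psi\in H^\infty$, let $\cM(\psi)$ be the $K_\infty$ norm of the smooth finite-energy solution with datum $\nabla^\perp\psi$. We recall that planar weak solutions in $L^\infty_tL^2\cap L^2_t\dot H^1$ are unique \cite[Chapter III]{Te}. For a unit vector $n$ and a scalar function $f$, put
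\[
\cR_nf=\cR(f\,n^\perp\otimes n^\perp)=\Delta^{-1}\partial_n\partial_{n^\perp}f .
\]

\begin{lemma}\label{lem:osc}
For $\Psi\in H^\infty$ and $A\in C_c^\infty(\R^2)$,
\[
\liminf_{\lambda\to\infty}\cM\big(\Psi+A\cos(\lambda n\cdot x)\big)\ge\max\Big\{\tfrac14\|A\|_\infty,\ \cM\big(\Psi-\tfrac14\cR_nA^2\big)\Big\}.
\]
\end{lemma}
\begin{proof}
Let $u_\lambda$ be the solution on the left. Write $u_\lambda=W+V$, where
\[
W=e^{-\lambda^2t}\nabla^\perp\big(A\cos(\lambda n\cdot x)\big)=e^{-\lambda^2t}\big(-\lambda A\sin(\lambda n\cdot x)\,n^\perp+O(1)\big).
\]
The field $W$ is supported in $\operatorname{supp}A$. Since $n^\perp\cdot\nabla$ annihilates the phase,
\[
|\nabla W|+|\partial_tW-\Delta W+W\cdot\nabla W|\le C\lambda^2e^{-\lambda^2t},
\]
with $C$ independent of $\lambda\ge1$. Thus
\[
\tfrac12\tfrac d{dt}\|V\|_2^2+\|\nabla V\|_2^2\le C\lambda^2e^{-\lambda^2t}\big(\|V\|_2^2+\|V\|_2\big).
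\]
By Gr\"onwall's lemma, $V$ is bounded in $L^\infty_tL^2\cap L^2_t\dot H^1$ uniformly in $\lambda$.

At $t=\lambda^{-2}$, the field $\sqrt t\,u_\lambda$ differs from $-e^{-1}A\sin(\lambda n\cdot x)n^\perp$ by $O(1/\lambda)$ in $L^2$. Taking mean squares on small balls, we see that the lower limit is at least $\|A\|_\infty/(e\sqrt2)\ge\frac14\|A\|_\infty$.

Now take a sequence of $\lambda$ that realizes the lower limit. By the Aubin-Lions lemma on $t\ge\epsilon$ and the uniform $L^\infty_tL^2$ bound, a subsequence of $V$ converges in $L^2_{loc}(\R^2\times[0,\infty))$ to some $U\in L^\infty_tL^2\cap L^2_t\dot H^1$. We pass to the limit in \eqref{weak}. We have $\|W\|_{L^1_tL^2}\to0$, $W(0)\to0$ in distributions, and
\[
\iint(W\otimes W):\nabla\varphi\to\frac14\int A^2(n^\perp\otimes n^\perp):\nabla\varphi(\cdot,0)=-\frac14\langle\nabla^\perp\cR_nA^2,\varphi(\cdot,0)\rangle .
\]
So $U$ is the finite-energy solution with stream function $\Psi-\frac14\cR_nA^2$ at $t=0$. Since $u_\lambda\to U$ in $L^2_{loc}$ for $t>0$, we conclude by lower semicontinuity of the $K_\infty$ norm.
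\end{proof}

Call $(\Psi,A,n)$ admissible if $\|\Psi\|_\infty<1$ and the lower limit in Lemma \ref{lem:osc} exceeds $\Lambda$. By the lemma, $(0,A,n)$ is admissible whenever $\|A\|_\infty>4\Lambda$. Given an admissible triple, we construct another one, $(\Psi',A',\nu)$, with
\begin{equation}\label{rec}
\|A'\|_\infty\le4\sqrt{1+\|A\|_\infty}.
\end{equation}

Let $\nu$ be $n$ rotated by $\pi/4$, and let $c_A=1+\|A\|_\infty$. Let $0\le\chi\le1$ be a smooth radial cut-off equal to $1$ on $\operatorname{supp}A$. Set
\begin{align*}
A'&=\chi\sqrt{8\big(c_A+A\cos(\lambda n\cdot x)\big)},\\
\Psi'&=\Psi+A\cos(\lambda n\cdot x)+\tfrac14\cR_\nu(A')^2\\
&=\Psi+2c_A\cR_\nu\chi^2+(1+2\cR_\nu)\big(A\cos(\lambda n\cdot x)\big).
\end{align*}
Then $A'\in C_c^\infty$, $\Psi'\in H^\infty$, and \eqref{rec} holds. For a radial $f\in C_c^\infty$,
\[
\cR_\nu f(x)=\frac{(\nu\cdot x)(\nu^\perp\cdot x)}{|x|^4}\int_0^{|x|}\sigma^2f'(\sigma)\,d\sigma .
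\]
So $\|\cR_\nu\chi^2\|_\infty$ is as small as we like if $\chi$ is a suitable logarithmic cut-off. The symbol of $1+2\cR_\nu$ vanishes in the directions $\pm n$. By dominated convergence on the Fourier side, the last term of $\Psi'$ tends to zero uniformly as $\lambda\to\infty$.

We choose $\chi$, and then $\lambda$, so that $\|\Psi'\|_\infty<1$ and $\cM(\Psi+A\cos(\lambda n\cdot x))>\Lambda$. Since $\Psi'-\frac14\cR_\nu(A')^2=\Psi+A\cos(\lambda n\cdot x)$, Lemma \ref{lem:osc} shows that $(\Psi',A',\nu)$ is admissible.

The iterates of $x\mapsto4\sqrt{1+x}$ converge to $8+4\sqrt5<17$. After finitely many steps we therefore have an admissible triple with $\|A\|_\infty\le17$. Take $\psi_0=\Psi+A\cos(\lambda n\cdot x)$ with $\lambda$ large. The last assertion of the theorem follows from $\|\nabla^\perp\psi_0\|_{BMO^{-1}}\le C\|\psi_0\|_\infty$. \qed

\appendix
\section{Proof of Lemma \ref{lem:ker}}\label{app}
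By scaling and linearity, it suffices to bound
\[
\int_0^1\!\!\int_{\R^2}\frac{s^{\frac\gamma2-1}\,dz\,ds}{(|x-z|+\sqrt{1-s})^3\,(|z|+\sqrt s)^{\gamma}}
\]
by $C\ell^{-\gamma}$, where $\ell=1+|x|$. The region $|z|\ge\ell/2$ contributes at most
\[
C\ell^{-\gamma}\int_0^1(1-s)^{-1/2}s^{\gamma/2-1}ds\le C\ell^{-\gamma}.
\]
Now let $|z|<\ell/2$. If $|x|\ge3$ or $s\le1/2$, then $|x-z|+\sqrt{1-s}\ge c\ell$. The contribution of this part is at most
\[
C\ell^{-3}\int_0^1s^{\frac\gamma4-1}ds\int_{|z|<\ell}|z|^{-\gamma/2}dz\le C\ell^{-1-\gamma/2}\le C\ell^{-\gamma}.
\]
In the remaining case $|x|<3$ and $s>1/2$, the contribution is at most $C\int_{1/2}^1(1-s)^{-1/2}ds\le C$. \qed

\end{document}
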